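\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\Gar}[1]{\mathbb{G}_{\mathrm{a}(#1)}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\St}{\mathrm{St}}
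\newcommand{\id}{\mathrm{id}}
\newcommand{\Tilt}{\mathsf{Tilt}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cone}{cone}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Tilting modules and higher Frobenius kernels]{Support varieties of tilting modules\\ for higher Frobenius kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group in characteristic larger than its Coxeter number. We divide the variety of $r$-tuples of commuting nilpotent elements into finitely many strata, and we prove that the support varieties of tilting modules for the $r$-th Frobenius kernel are exactly the closed unions of strata. The support of an indecomposable tilting module is the smallest closed union of strata containing one particular stratum. It follows that the inclusion order on thick tensor ideals of tilting modules, and with it the order on antispherical $p$-cells, is a closure order on commuting varieties.
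\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $\bk$ whose characteristic $p$ exceeds the Coxeter number $h$, and let $\cN$ be the nilpotent cone. For a quantum group at a root of unity, the nilpotent cone controls the tensor structure of tilting modules~\cite{ostrik, bez}. The cohomology of an indecomposable tilting module is zero or comes from a simple perverse-coherent sheaf, its support variety is an orbit closure, and inclusion of tensor ideals is inclusion of supports.

Two things go wrong for $G$ itself. The first was exhibited by Achar and Hardesty in their calculations for $PGL_3$~\cite{ah:pgl3}: perverse-coherent sheaves lose the positivity property on which the quantum theory rests. They later found a substitute for the simple objects, the silting complexes of~\cite{ah:silt}. The second is that $\cN$ is too small. There are infinitely many tensor ideals and only finitely many nilpotent orbits, and it is asked in~\cite{ahr:conj} how the ideals are related to support varieties.

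We answer this question by using all the Frobenius kernels $G_r$. Support varieties for $G_r$ lie in the variety $\cN_r$ of commuting $r$-tuples of nilpotent elements, which in general has infinitely many $G$-orbits. We attach to a tuple a \emph{type}, by taking an associated cocharacter of its first entry, projecting the other entries to the corresponding Levi subalgebra, and repeating. There are finitely many types, and the tuples of a given type form a \emph{stratum}. Our main result, Theorem~\ref{thm:main}, says the following for every $r \ge 1$.
\begin{itemize}
\item A subset of $\cN_r$ is the support variety of a tilting module if and only if it is a closed union of strata.
\item The support variety of an indecomposable tilting module $T$ is the smallest closed union of strata containing a certain stratum $c_r(T)$.
\end{itemize}
This may be viewed as a version of the Humphreys conjecture~\cite{humphreys} for higher Frobenius kernels. To put it in context, here is the earlier work known to us.
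\begin{itemize}
\item For $r = 1$, the Humphreys conjecture was proved for $SL_n$ in~\cite{hardesty} and for $p \gg 0$ in~\cite{ahr:hum}. Its relative version was proved for $p > h$ in~\cite{ah:silt}.
\item For $r \ge 2$, supports of induced and simple $SL_2$-modules were computed in~\cite{sfb}, and supports of simple modules for classical groups in large characteristic were reduced to the case $r=1$ in~\cite{sobaje:class}.
\item The thick tensor ideals of tilting modules form a known chain for $SL_2$ and $SL_3$; see~\cite[Example~2.3]{newton}. For general $G$, a recursive parametrization of the cells was conjectured in~\cite{ahr:conj}.
\end{itemize}

The theorem has the following consequences.
\begin{itemize}
\item An indecomposable tilting module $T'$ lies in the tensor ideal generated by $T$ if and only if, for each $r$, the stratum $c_r(T')$ can be reached from $c_r(T)$ by a chain of degenerations. This is the modular counterpart of Bezrukavnikov's description of the order on cells~\cite{bez:psaf}.
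\item Already for $GL_4$, this order is not the lexicographic order on sequences of nilpotent orbits, and a support variety can be larger than the closure of its generic stratum.
\item The support of the minimal tilting complex of any $G$-module is determined by the support of the module.
\end{itemize}

We should say what is not done here. Every cell contains a tilting module with nonzero $G_1$-cohomology, and for these modules Proposition~\ref{prop:lv} expresses $c_r(T)$ through the Lusztig--Vogan bijection and a tilting module for a centralizer. For an arbitrary highest weight we have only the extremal characterization in Corollary~\ref{cor:minimal}. We also give no combinatorial rule for the degenerations of strata.

The deepest input is the main theorem of~\cite{ah:silt}. We also adapt the Steenrod operation argument of Serre~\cite{serre} and its versions for group schemes~\cite{sfb, bikp}, the kernel bundles of Friedlander and Pevtsova~\cite{fp:bundles}, and Carlson's connectedness theorem in the form given by Balmer~\cite{balmer:conn}. Minimal tilting complexes were used to study tensor ideals by Gruber~\cite{gruber}.

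Section~\ref{sec:prelim} introduces the strata. Sections~\ref{sec:ideals} and~\ref{sec:realize} concern supports of arbitrary complexes of $G$-modules, and Section~\ref{sec:orbit} studies the cohomology of tilting modules along one orbit. The main theorem is proved in Section~\ref{sec:main}, and Section~\ref{sec:appl} contains applications and examples.

\section{Preliminaries on commuting nilpotent elements}\label{sec:prelim}

\subsection{Notation and conventions}

The number $h$ is the largest Coxeter number of a simple factor of $G$. Everything below is trivial for a torus, so we may assume that $p$ is odd. Let $U$ be the unipotent radical of a Borel subgroup, with Lie algebra $\fu \subset \fg$. We write $M^{(1)}$ for the Frobenius twist of a module, $\St$ for the Steinberg module, and $\St_r = \St \otimes \cdots \otimes \St^{(r-1)}$.

For an algebraic group $H$, let $\sD(H)$ be the bounded derived category of finite-dimensional $H$-modules, and put $\End M = M \otimes M^*$. The thick tensor ideal of $\sD(H)$ generated by $K$ is denoted by $\sI(K)$. Since all objects are dualizable, $\sI(K) = \sI(K \otimes K) = \sI(\End K)$.

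Suppose that $H^\circ$ is reductive and that $p \nmid |H/H^\circ|$. Then $\sD(H)$ is the bounded homotopy category of the category $\Tilt(H)$ of tilting modules (see~\cite{ah:silt} for the disconnected case). Every object is represented by a unique \emph{minimal tilting complex}, whose differentials lie in the radical. If $T$ is tilting, then $\sI(T)$ consists of the objects whose minimal complex has as its terms summands of modules $T \otimes T'$ with $T'$ tilting. In particular, an indecomposable tilting module in $\sI(T_1 \oplus T_2)$, with $T_1$ and $T_2$ tilting, lies in $\sI(T_1)$ or in $\sI(T_2)$.

The next lemma is standard; cf.~\cite{bondarko}.

\begin{lem}\label{lem:full}
Let $\cS$ be an additive subcategory of a triangulated category $\sD$, with $\Hom(S,S'[i]) = 0$ for $S,S' \in \cS$ and $i > 0$. Let $\sD_0$ be a thick subcategory generated by objects of $\cS$. Then $\cS \to \sD/\sD_0$ is full.
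\end{lem}
\begin{proof}
Represent a morphism by $S \xrightarrow{f} Y \leftarrow S'$, where the cone $X$ of $S' \to Y$ lies in $\sD_0$. There is a triangle $X' \to X \to X'' \to$ in $\sD_0$ with $\Hom(S,X'') = 0$ and $\Hom(X',S'[1]) = 0$. Thus $S \to X$ factors through $X'$, and $X' \to X$ lifts to $Y$. After subtracting from $f$ a map that factors through $X'$, we can lift it to $S'$.
\end{proof}

\subsection{Support varieties}\label{ss:support}

Since $p > h$, there is a $G$-equivariant exponential map on $\cN$, which identifies $\fu$, equipped with the Campbell--Hausdorff product, with $U$. Let $\cN_r = \cN_r(G)$ be the variety of commuting tuples $x = (x_1, \dots, x_r)$ in $\cN$. Every such tuple is conjugate to one in $\fu^r$, and the formula
\[
\varepsilon_x(t) = \exp(t^{p^{r-1}}x_1)\exp(t^{p^{r-2}}x_2) \cdots \exp(tx_r)
\]
identifies $\cN_r$ with the variety of homomorphisms $\Gar{r} \to G$; see~\cite{sobaje:exp}. We write $x' = (x_2, \dots, x_r)$. A \emph{cone} is a subset stable under $\tau \cdot x = (\tau^{p^{r-1}}x_1, \dots, \tau x_r)$, $\tau \in \bk^\times$.

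Embed $\cN_r$ in $\cN_{r+1}$ by appending a zero, and let $\cN_\infty$ be the union. For $Y \subset \cN_r$, the \emph{cylinder} $\widehat Y \subset \cN_\infty$ is the set of $x$ such that $(x_1, \dots, x_r) \in Y$.

Let $u_x$ be the image under $\varepsilon_x$ of the distribution dual to $t^{p^{r-1}}$. For $M \in \sD(G)$, let $V_r(M)$ be the set of $x \in \cN_r$ such that $M$ is not a perfect complex over $\bk[u]/(u^p)$, where $u$ acts as $u_x$. Put $V(M) = \bigcup_r V_r(M)$. The same definitions apply to subgroup schemes of $G$. By~\cite{sfb}, $V_r(M)$ is a closed $G$-stable cone, it is identified with the support of $H^\bullet(G_r, \End M)$, and
\[
V(M \otimes N) = V(M) \cap V(N), \qquad V(N^{(1)}) = \{ x \mid x' \in V(N) \}.
\]
If $M \in \sI(K)$, then $V(M) \subset V(K)$.

Let $\fa \subset \fu$ be an abelian subalgebra. The distribution algebra of $\exp(\fa)$ is a polynomial algebra truncated at $p$-th powers, generated by the divided powers $y^{(p^i)}$ with $y$ in a basis of $\fa$. Modulo the square of the augmentation ideal, $y^{(p^i)}$ is additive and $p^i$-semilinear in $y$, and
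\begin{equation}\label{eqn:linear}
u_x \equiv x_1 + x_2^{(p)} + \cdots + x_r^{(p^{r-1})} \qquad\text{for $x \in \fa^r$.}
\end{equation}
Whether $M$ is perfect over such an element depends only on this congruence class~\cite[Proposition~2.2]{fp:pi}. High divided powers act on $M$ by zero, so
\begin{equation}\label{eqn:finite}
V(M) = \widehat{V_s(M)} \qquad\text{for $s \gg 0$.}
\end{equation}

Let $R_d$ be the $\Ga$-module of polynomials of degree less than $d$. The module $R_{p^{r-1}}$ is free over $\Gar{r-1}$, and its support over $\Gar{r}$ consists of the homomorphisms $t \mapsto \tau t$. Hence, for $x \in \cN_r$,
\begin{equation}\label{eqn:test}
x \notin V(M) \quad\Longleftrightarrow\quad \text{$\varepsilon_x^*M \otimes R_{p^{r-1}}$ is perfect over $\Gar{r}$.}
\end{equation}

We will twice use the following construction. Let $z \in \cN_{r-1}$ have nonzero last entry, so that $\varepsilon_z$ is an embedding. Let $E$ be its image, and let $Q$ be $R_{p^{r-2}}$, regarded as an $E$-module. Let $\Gamma_z \subset G_r$ be the preimage of $E^{(1)}$ under the Frobenius map. Then $\Gamma_z/G_1 \cong E^{(1)}$, and the support of the $\Gamma_z$-module $Q^{(1)}$ consists of the $x \in \cN_r$ with $x' = \tau \cdot z$ for some $\tau \in \bk$.

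\subsection{Associated cocharacters}\label{ss:cochar}

Let $C \subset \cN$ be an orbit, let $e \in C$, and let $\phi$ be a cocharacter associated to $e$. It defines a grading $\fg = \bigoplus \fg(k)$ and a parabolic subgroup $P$ with Levi factor $L$, where $\fl = \fg(0)$. Put $Z = G^e \cap L$. We use the following facts from~\cite{jantzen:nilp}. The centralizer $G^e$ lies in $P$, the group $Z$ is a Levi factor of it, and $[\fl,e] = \fg(2)$. The map $G \times^P \fg({\ge}2) \to \ol{C}$ is an isomorphism over $C$.

The order of $Z/Z^\circ$ is prime to $p$, and tilting $G$-modules restrict to tilting $Z$-modules~\cite[Corollary~1.2]{ah:good}. The same is true for tilting $L$-modules, because each indecomposable one is, up to a character of $L$, a summand of a tilting $G$-module. The support of a $Z$-module means its support over $Z^\circ$; it is $Z$-stable.

A cocharacter of a Levi subgroup is associated to an element of its Lie algebra in that subgroup if and only if it is associated in $G$~\cite{fr}. We need a similar fact for $Z^\circ$.

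\begin{lem}\label{lem:centralizer}
The prime $p$ exceeds the Coxeter number of $Z^\circ$. If $y \in \fz$ is nilpotent, then every cocharacter associated to $y$ in $Z^\circ$ is associated to $y$ in $G$, and the exponential maps of $Z^\circ$ and $G$ agree on $\bk y$.
\end{lem}
\begin{proof}
We may assume that $e \ne 0$. Unipotent elements of $Z^\circ$ have order at most $p$, so $p$ is at least the Coxeter number of $Z^\circ$~\cite{testerman}. Equality would require a factor of type $A_{p-1}$, whose rank exceeds that of every simple factor of $G$.

The group $Z$ is the centralizer of the image $S$ of an optimal $SL_2$-homomorphism for $e$, and $S$ is $G$-completely reducible~\cite{mcninch:sl2}. Since $S$ fixes $y$, it lies in the Kempf parabolic subgroup of $y$, and hence in one of its Levi factors. So some optimal cocharacter for $y$ centralizes $S$, and lies in $Z^\circ$. It follows that the cocharacters that are optimal for $y$ in $Z^\circ$ are optimal in $G$. Associated cocharacters are exactly the multiples of optimal ones for which $y$ has weight $2$~\cite[Theorem~21]{mcninch:ground}, and this proves the second claim.

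Such a cocharacter has weights at most $2h-2$ on $\fg$. If $\psi(t)$ is the exponential of $ty$ in $Z^\circ$, then homogeneity gives $\log \psi(t) = ty + \sum_{1 < k < h} t^k y_k$. This is an additive function of $t$, so the $y_k$ vanish.
\end{proof}

\subsection{Types and strata}

Let $x \in \cN_r$, and apply the notation above to $e = x_1$. The other entries of $x$ lie in $\fg^e \subset \fp$. Their components in $\fg(0)$ form a tuple
\[
\bar x' \in \cN_{r-1}(Z^\circ) \subset \cN_{r-1}(L).
\]
A sequence of cocharacters $(\phi_1, \dots, \phi_r)$ is \emph{adapted} to $x$ if $\phi_1 = \phi$ is associated to $x_1$ and $(\phi_2, \dots, \phi_r)$ is adapted to $\bar x'$ in $L$. Two choices of $\phi$ are conjugate by an element of the unipotent radical of $G^e$, which also matches the two tuples $\bar x'$. So the conjugacy class of an adapted sequence depends only on $x$. We call it the \emph{type} of $x$.

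There are finitely many types of length $r$. Each can be written as $c = (C,c')$, where $c'$ is a type of length $r-1$ for $L$. The \emph{stratum} $S_c \subset \cN_r$ is the set of tuples of type $c$; it is a $G$-stable cone. A union of strata is called \emph{saturated}. Put
\[
Y_c = \text{the smallest closed saturated subset of $\cN_r$ that contains $S_c$,}
\]
and write $d \le c$ if $S_d \subset Y_c$. Thus $\le$ is the transitive closure of the relation ``$S_d$ meets $\ol{S_c}$.'' We also use the lexicographic partial order: $(D,d') \prec (C,c')$ if $D \subset \ol{C} \smallsetminus C$, or if $D = C$ and $d' \prec c'$.

\begin{lem}\label{lem:fusion}
A sequence adapted to $y \in \cN_r(Z^\circ)$ in $Z^\circ$ is adapted to $y$ in $L$. Two elements of $\cN_r(Z^\circ)$ have the same type in $L$ if and only if their types in $Z^\circ$ are conjugate under $Z$.
\end{lem}
\begin{proof}
Each term of the sequence is an associated cocharacter in a Levi subgroup of $Z^\circ$. By Lemma~\ref{lem:centralizer} it is associated in $G$, and hence in the corresponding Levi subgroup of $L$. This proves the first claim.

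Now suppose that $l \in L$ conjugates one sequence of commuting cocharacters of $Z^\circ$ to another, and let $A$ be the torus generated by the second. Both $e$ and $l \cdot e$ lie in $\fg(2)^A$. Taking $A$-invariants in $[\fl,e] = [\fl, l \cdot e] = \fg(2)$, we see that both have dense orbits in $\fg(2)^A$ under the centralizer $L^A$. So $l'l \in Z$ for some $l' \in L^A$, and $l'l$ conjugates the first sequence to the second.
\end{proof}

\begin{lem}\label{lem:degen}
Let $Y \subset \cN_r$ be a closed $G$-stable cone, and let $x = (e,x') \in Y$. Then $Y$ contains a tuple $y = (e,y')$, where $y' \in \cN_{r-1}(Z^\circ)$ has the same type in $Z^\circ$ as $\bar x'$. We can choose $y$ so that $Y$ also contains $(y_1, \dots, y_j, 0, \dots, 0)$ for all $j$.
\end{lem}
\begin{proof}
We construct, by induction on $r$, a tuple $y$ and a sequence $(\phi_i)$ adapted to both $x$ and $y$, with two properties: $y_j$ has weight $2\delta_{ij}$ for $\phi_i$, and $x_j - y_j$ involves only weights greater than $2p^{1-j}$ for the rational cocharacter $\gamma = \sum_i p^{1-i}\phi_i$.

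Take $y_1 = e$ and $\phi_1 = \phi$, and obtain the remaining data by applying the induction hypothesis to $\bar x'$ in $Z^\circ$. By Lemma~\ref{lem:fusion}, it only remains to check that the weights of $\gamma$ on $\fg(k)$ exceed $2/p$ when $k \ge 1$.

Fix $i \ge 2$. The cocharacter $\phi_i$ is associated to a nilpotent element of $\fl$. Choose positive roots for which $\phi$ is dominant and $\phi_i$ is dominant for $L$. Then $\phi_i$ takes values at most $2$ on the simple roots of $L$, and it is negated by the longest element $w_L$ of the Weyl group of $L$. Its lowest weight on $\fg(k)$ occurs at a root $\beta$ that is antidominant for $L$. Both $\beta$ and $w_L\beta$ are positive roots, so $w_L\beta - \beta$ is a sum of at most $h-2$ simple roots of $L$. Hence $\la \beta, \phi_i \ra \ge -(h-2)$. The weights of $\gamma$ on $\fg(k)$ are therefore at least
\[
1 - \frac{h-2}{p-1} \ge \frac{2}{p-1} > \frac{2}{p}.
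\]

Now conjugate $x$ by $\gamma(t)$ and multiply the $j$-th entry by $t^{-2p^{1-j}}$. The result lies in $Y$, and tends to $y$ as $t \to 0$. Taking limits under $\phi_r, \phi_{r-1}, \dots$ then removes the entries of $y$ one at a time.
\end{proof}

In particular, for any $M \in \sD(G)$ and any closed saturated $Y \subset \cN_r$,
\begin{equation}\label{eqn:cylinder}
V_r(M) \subset Y \quad\Longrightarrow\quad V(M) \subset \widehat Y.
\end{equation}

\section{Tensor ideals in the derived category}\label{sec:ideals}

\begin{thm}\label{thm:thick}
Let $K, M \in \sD(G)$. If $V(M) \subset V(K)$, then $M \in \sI(K)$. The same holds for a group with identity component $G$ whose component group has order prime to $p$.
\end{thm}

The proof uses the following lemma.

\begin{lem}\label{lem:ga}
Let $N$ be a finite-dimensional $\Ga$-module, and let $\theta \in H^i(\Ga,N)$ with $i \ge 2$. Then $\theta \otimes \id_{R_q} = 0$ for every sufficiently large power $q$ of $p$.
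\end{lem}
\begin{proof}
Write elements of $R_q \otimes R_d$ as polynomials in $s$ and $t$. The invariant $(s-t)^{q-1}$ is a nondegenerate tensor in $R_q \otimes R_q$, so we must show that the corresponding map $\bk \to R_q \otimes R_q$ kills $\theta$.

Since $\bk[t]$ is injective, $\theta$ dies in $H^i(N \otimes R_d)$ for some $d$. It is thus the boundary of a class $\theta' \in H^{i-1}(N \otimes R_d/\bk)$. As $i - 1 \ge 1$, the class $\theta'$ dies in $H^{i-1}(N \otimes R_d/\bk \otimes R_{d'})$ for some $d'$. Take $q \ge d + d'$, and consider the exact sequences
\begin{gather*}
0 \to \bk \to R_d \to R_d/\bk \to 0, \\
0 \to R_q \otimes R_q \to R_q \otimes R_{q+d+d'} \to R_q \otimes R_{d+d'} \to 0,
\end{gather*}
where the last surjection is the $q$-th divided derivative in $t$. The map $f \mapsto (s-t)^{q-1}f(t)$ is a morphism from the first sequence to the second. The induced map $g$ on the right-hand terms has image in $R_q \otimes R_d$. By multiplication in the variable $t$, it therefore extends to $R_d/\bk \otimes R_{d'}$. So $g$ kills $\theta'$, and the map on the left-hand terms kills $\theta$.
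\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thick}]
Complete the coevaluation to a triangle $J \xrightarrow{\zeta} \bk \to \End K \to$. Then $M \in \sI(K)$ if and only if $\zeta^{\otimes m} \otimes \id_M = 0$ for some $m$~\cite[Proposition~2.15]{balmer:sss}. Restriction to $U$ is injective on cohomology, and so is extension of scalars. It is thus enough to prove that $M \in \sI(K)$ in $\sD(H)$ for $H = \exp(\fh)$, where $\fh$ is any subalgebra of $\fu \otimes \F$ and $\F \supset \bk$ is algebraically closed. We use induction on $\dim \fh$, and we enlarge $\F$ freely.

If $\fh$ is abelian, then $K$ and $M$ are complexes of modules over a truncated polynomial algebra in finitely many variables. By~\eqref{eqn:linear}, the rank variety of $M$ is contained in that of $K$. By~\cite{ci}, $M$ lies in the thick subcategory generated by $K$.

Suppose from now on that $\fh$ is not abelian, and put $\mathfrak{v} = \fh/[\fh,\fh]$. Each $\chi \in \mathfrak{v}^*$ defines a homomorphism $H \to \Ga$. We write $R_q^\chi$ for the pullback of $R_q$.

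\emph{Step 1. There is a power $q = p^n$ such that $M \otimes R_q^\chi \in \sI(K)$ for all nonzero $\chi$, over all extensions of $\F$.} Fix $\chi$. By induction, some $f = \zeta^{\otimes m} \otimes \id_M$ vanishes on the kernel of $\chi$. By Frobenius reciprocity, the composition of $f$ with $M \to M \otimes R_d^\chi$ is zero for some $d$. So $f$ factors through $\id_M \otimes \eta$, where $\eta: (R_d/\F)[-1] \to \F$ is the connecting map. Lemma~\ref{lem:ga}, applied to $\eta \otimes \eta$, shows that $f \otimes f \otimes \id_{R_q^\chi} = 0$ for large $q$. Hence $M \otimes R_q^\chi \in \sI(K)$.

For given $m$ and $q$, the vanishing of $\zeta^{\otimes m} \otimes \id_{M \otimes R_q^\chi}$ spreads from the generic point of a subvariety of $\mathfrak{v}^* \smallsetminus 0$ to an open subset of it. It also persists when $q$ increases, since $R_q$ is a tensor factor of $R_{pq}$. Noetherian induction gives a single $q$.

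\emph{Step 2. Relations in $H^\bullet(H,\F)$.} The ring $H^\bullet(\Ga,\F)$ has generators $\lambda_i$ of degree $1$ and $\xi_i$ of degree $2$, for $i \ge 1$. The nonzero Steenrod operations on them are
\[
\mathcal{P}^0\lambda_i = \lambda_{i+1}, \qquad \beta\mathcal{P}^0\lambda_i = -\xi_i, \qquad \mathcal{P}^0\xi_i = \xi_{i+1}, \qquad \mathcal{P}^1\xi_i = \xi_i^p;
\]
see~\cite{bikp}. Let $\lambda_i(\chi)$ and $\xi_i(\chi)$ be their pullbacks to $H$. The class $\xi_i(\chi)$ is additive and $p^i$-semilinear in $\chi$.

Choose a linear form on $\fh$ that vanishes on $[\fh,[\fh,\fh]]$ but not on $[\fh,\fh]$. Its composition with the bracket is a nonzero alternating form $\omega = \sum_a \chi_a \wedge \chi'_a$ on $\mathfrak{v}$. By the Campbell--Hausdorff formula, $\omega$ is a coboundary on $H$. So $\sum_a \lambda_i(\chi_a)\lambda_i(\chi'_a) = 0$ for $i = 1$, and then for all $i$ by applying $\mathcal{P}^0$. Now apply $\beta\mathcal{P}^0$, then $\mathcal{P}^1, \mathcal{P}^p, \dots, \mathcal{P}^{p^{s-1}}$, and finally $\beta\mathcal{P}^{p^s}$. With $j = i+s+1$, we obtain
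\begin{equation}\label{eqn:relation}
\sum_a \big( \xi_i(\chi_a)^{p^{j-i}}\xi_j(\chi'_a) - \xi_i(\chi'_a)^{p^{j-i}}\xi_j(\chi_a) \big) = 0 \qquad\text{for all $i < j$.}
\end{equation}

\emph{Step 3. Conclusion.} For $N \in \sD(H)$, put $\hat H(N) = \varinjlim_m \Hom^\bullet(J^{\otimes m},N)$. This is a cohomological functor that commutes with extension of scalars. Since $N^*$ is built from trivial modules, $\hat H(N) = 0$ if and only if $N \in \sI(K)$.

Suppose that $\hat H(N) \ne 0$, and let $y,z \in H^2(H,\F)$. We claim that, after enlarging $\F$, there is a pair $(a,b) \ne 0$ with $\hat H(N \otimes \cone(ay+bz)) \ne 0$. If $y$ does not act bijectively on $\hat H(N)$, take $(1,0)$. Otherwise $z/y$ is an operator on $\hat H(N)$. If it has an eigenvalue $c$, then $z - cy$ is not injective. If it has none, then $z - cy$ is not surjective for $c$ transcendental over $\F$. This proves the claim.

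Assume now that $M \notin \sI(K)$. A class acts nilpotently on its own cone. By tensoring repeatedly with cones, we obtain an object $N \in \sI(M)$ with $\hat H(N) \ne 0$, together with vectors $v_1, \dots, v_n \in \mathfrak{v}$, such that $\xi_i(\chi)$ acts nilpotently on $N$ when $\chi(v_i) = 0$ and bijectively on $\hat H(N)$ when $\chi(v_i) \ne 0$. If $v_i$ and $v_j$ are nonzero, the left side of~\eqref{eqn:relation} acts on $\hat H(N)$ as $\omega(v_i,v_j)^{p^j}$ times a bijection, plus a commuting nilpotent operator. So $\omega(v_i,v_j) = 0$.

Since $\omega \ne 0$, some nonzero $\chi$ vanishes on all the $v_i$. Then $\hat H$ does not vanish on $N \otimes \bigotimes_{i \le n} \cone(\xi_i(\chi))$. Over $\Ga$, both $\bigotimes_{i \le n} \cone(\xi_i)$ and $R_q$ have support $\{x_1 = \cdots = x_n = 0\}$, so the first lies in $\sI(R_q)$ by the abelian case. Hence $N \otimes R_q^\chi \notin \sI(K)$, which contradicts Step~1.
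\end{proof}

\section{Complexes with prescribed support}\label{sec:realize}

Let $E = \Gar{r}$ act on an affine variety, and let $\cF$ be an equivariant coherent sheaf. The group $H^1(E,\cF)$ is a finitely generated module over the ring of $p^r$-th powers of functions. By flatness, its completion at a point $z$ is $H^1(E,\cF_z^\wedge)$. Thus $\cF$ is a projective $E$-module if and only if all its completed stalks are.

\begin{lem}\label{lem:stalk}
If $\cF$ is locally free and its fiber $\cF(z)$ is projective over the stabilizer $E_z$, then $\cF_z^\wedge$ is projective over $E$.
\end{lem}
\begin{proof}
Filter $\cF_z^\wedge$ by the powers of the ideal of the orbit $E/E_z$. Each subquotient is induced from an $E_z$-module of the form $\cF(z) \otimes N$, so it is projective and injective. Hence $\cF_z^\wedge$ is the product of the subquotients.
\end{proof}

\begin{lem}\label{lem:fixed}
Let $\cE$ be an equivariant vector bundle on a projective $G$-variety $X$. Then $x$ lies in the support of $R\Gamma(X, \cE \otimes \cE^*)$ if and only if $\varepsilon_x$ fixes a point $z \in X$ such that $\cE(z)$ is not free over $u_x$.
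\end{lem}
\begin{proof}
Let $E = \Gar{r}$ act through $\varepsilon_x$, and put $R = R_{p^{r-1}}$. Suppose that there is no such point. Then every fiber of $\cE \otimes \cE^* \otimes R$ is projective over its stabilizer: at a fixed point by~\eqref{eqn:test}, and elsewhere because the stabilizer lies in $\Gar{r-1}$. So a \v{C}ech complex for this bundle consists of projective $E$-modules, and $x$ is not in the support.

Conversely, if $z$ is fixed, the coevaluation of $\cE(z)$ factors through $R\Gamma(X,\cE \otimes \cE^*)$ in $\sD(E)$. If the latter becomes perfect on tensoring with $R$, then so does $\cE(z)$.
\end{proof}

\begin{lem}\label{lem:steinberg}
We have $V(\St_r) = \{ x \mid x_1 = \cdots = x_r = 0 \}$.
\end{lem}
\begin{proof}
It is enough to treat $\St$. One inclusion follows from~\eqref{eqn:cylinder}. For the other, let $z$, $\Gamma_z$ and $Q$ be as in \S\ref{ss:support}. The module $\St \otimes Q^{(1)}$ is not projective over $\Gamma_z$, because $\Hom_{G_1}(\St, \St \otimes Q^{(1)}) = Q^{(1)}$ is not projective over $\Gamma_z/G_1$. So its support has a nonzero point, which must have the form $(0,\tau \cdot z)$.
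\end{proof}

\begin{prop}\label{prop:realize}
For every nonempty closed $G$-stable cone $Y \subset \cN_r$, there is a $K \in \sD(G)$ with $V(K) = \widehat Y$.
\end{prop}
\begin{proof}
For $x \in Y \smallsetminus 0$, the operator $u_x$ acts freely on $\St_r$. Its kernel $N_x$ has constant dimension and is unchanged when $x$ is rescaled. Let $X$ be the set of tuples $(N_x, \ell_1, \dots, \ell_r)$, where $x \in Y \smallsetminus 0$ and $\ell_j \subset \fg$ is a line containing $x_j$. It is a closed subvariety of the product of a Grassmannian with $\mathbb{P}(\fg)^r$, because $(Y \smallsetminus 0)/\Gm$ is projective. Let $\cE$ be the tautological bundle with fibers $N_x$, and put $K = \St_r \oplus R\Gamma(X,\cE \otimes \cE^*)$.

Let $y \in \cN_s$ with $s \ge r$. If $\varepsilon_y$ fixes a point $(N_x,\ell_1, \dots, \ell_r)$, then it fixes each $x_j$, and so the entries of $y$ commute with those of $x$. Conversely, if they commute, then $\varepsilon_y$ fixes some point with first component $N_x$.

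In this situation $N_x$ is free over $u_y$ if and only if $\St_r$ is free over $\bk[u_x,u_y]/(u_x^p,u_y^p)$. By Dade's lemma, this fails exactly when $au_x + bu_y$ does not act freely for some $(a,b) \ne 0$. By~\eqref{eqn:linear} and Lemma~\ref{lem:steinberg}, the last condition says that
\[
a^{p^{1-j}}x_j + b^{p^{1-j}}y_j = 0 \qquad\text{for all $j \le r$.}
\]
That is, $(y_1, \dots, y_r) = \tau \cdot x$ for some $\tau \in \bk$. Lemma~\ref{lem:fixed} now shows that $V(K) = \widehat Y$.
\end{proof}

\section{Cohomology of tilting modules along an orbit}\label{sec:orbit}

\subsection{Silting complexes}

For $M \in \sD(G)$, put $\sH(M) = H^\bullet(G_1,M)^{(-1)}$. This is a $(G \times \Gm)$-equivariant coherent sheaf on $\cN$, where $\Gm$ acts on $\fg$ with weight $-2$. Since tilting modules generate $\sD(G)$, the set $V_1(M)$ is the union of the supports of the $\sH(M \otimes T')$ with $T'$ tilting.

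Fix $C$, $e$, $\phi$, $P$, $L$ and $Z$ as in \S\ref{ss:cochar}. As in~\cite{ah:pgl3}, we let $\Gm$ act on fibers at $e$ through $t \mapsto (\phi(t),t)$. Its weights on the conormal space to $C$ in $\fg$ are then at least $2$. We use the following form of the main results of~\cite{ah:silt}.

\begin{thm}[Achar--Hardesty]\label{thm:ah}
For each orbit $C$ and each indecomposable tilting $Z$-module $X$, there is a complex $\cS(C,X) \in D^{\mathrm{b}}\mathsf{Coh}^{G \times \Gm}(\cN)$, with the following properties.
\begin{enumerate}
\item It is supported on $\ol{C}$. Away from $\ol{C} \smallsetminus C$, it is the vector bundle on $C$ with fiber $X$, on which $\Gm$ and the unipotent radical of $G^e$ act trivially.
\item The objects $\cS(C,X)[n]\la -n\ra$ have no positive-degree extensions between them, and $\cO_\cN$ is one of them.
\item There is a unique indecomposable tilting $G$-module $\sT(C,X)$ whose cohomology $\sH(\sT(C,X))$ is the total cohomology of $\cS(C,X)$, graded by the sum of the cohomological and internal degrees. The functor $\sH$ vanishes on all other indecomposable tilting modules.
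\end{enumerate}
The highest weight of $\sT(C,X)$ is given by the Lusztig--Vogan bijection.
\end{thm}

(The isogeny type of $G$ plays no role, since $p > h$ makes the simply connected cover of the derived subgroup \'etale.)

Let $\cT$ be the tensor ideal of tilting modules $T$ such that $V_1(T)$ contains no orbit strictly larger than $C$. For $T \in \cT$, the sheaf $\sH(T)$ is, near $C$, a vector bundle on $C$. Its fiber $\sW(T)$ at $e$ is a tilting $Z$-module of $\Gm$-weight $0$. Evaluation at $e$ gives a natural map
\[
\sw: \Hom_G(\bk,T) \to \Hom_Z(\bk,\sW(T)).
\]

\begin{lem}\label{lem:surj}
The map $\sw$ is surjective for all $T \in \cT$.
\end{lem}
\begin{proof}
We may assume that $T = \sT(C,X)$. A $Z$-invariant vector in $X$ is a morphism $\cO_\cN \to \cS(C,X)$ on the complement of $\ol{C} \smallsetminus C$. By Theorem~\ref{thm:ah}(1) and d\'evissage, the complexes supported on $\ol{C} \smallsetminus C$ are generated by objects $\cS(C',X')[n]\la -n\ra$. So Lemma~\ref{lem:full} extends the morphism to $\cN$. The extension is a $G$-invariant element of $H^0(G_1,T)$.
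\end{proof}

The cup product makes $\sW(\End T)$ an algebra and $\sW(T \otimes T')$ a module over it, and $\sw: \End_G(T) \to \sW(\End T)$ is a ring homomorphism. If $f$ is an automorphism of $T$ and $\sw(f)$ factors through a $Z$-module $X$, then $\sw(f)$ acts on $\sW(T \otimes T')$ by an automorphism that factors through $X \otimes \sW(T \otimes T')$. Hence
\begin{equation}\label{eqn:unit}
\sW(T \otimes T') \in \sI(X) \qquad\text{for all tilting $T'$.}
\end{equation}

\subsection{Minimal tilting complexes}

Let $\sF(M) \in \sD(Z)$ be the derived fiber at $e$ of $\sH(M)$, regarded as a sheaf on $\fg$. It is graded by $\Gm$.

\begin{lem}\label{lem:spectral}
Let $M$ be represented by a bounded complex $T^\bullet$ in $\cT$. Near $C$, the sheaf $\sH(M)$ has a filtration whose subquotients are the vector bundles on $C$ with fibers $H^i(\sW(T^\bullet))$, placed in $\Gm$-weight $i$. If $\sF(M)$ lies in a thick tensor ideal of $\sD(Z)$, then so does $\sW(T^\bullet)$.
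\end{lem}
\begin{proof}
Consider the spectral sequence $H^j(G_1,T^i) \Rightarrow H^{i+j}(G_1,M)$ near $C$. On every page, each column is a vector bundle on $C$ whose fiber has weight $0$. The differential $d_k$ changes $j$ by $1-k$, so it vanishes for $k \ge 2$. This gives the filtration.

The derived fiber of a bundle on $C$ is built from the tensor products of its fiber with the exterior powers of the conormal space. So the weight-$i$ part of $\sF(M)$ is built from $H^i(\sW(T^\bullet))$ and from objects in the ideal generated by the $H^j(\sW(T^\bullet))$ with $j < i$. The last claim follows by induction on $i$.
\end{proof}

\begin{lem}\label{lem:minimal}
Let $T^\bullet$ be the minimal tilting complex of $M$, and let $X$ be a tilting $Z$-module, possibly zero. Suppose that all $T^i$ lie in $\cT$, and that $\sF(M \otimes T') \in \sI(X)$ for all tilting $T'$. Then $\sW(T^i \otimes T') \in \sI(X)$ for all $i$ and all tilting $T'$.
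\end{lem}
\begin{proof}
By Lemma~\ref{lem:spectral}, the complex $\sW(\End T^\bullet)$ lies in $\sI(X)$. It is therefore homotopy equivalent to a complex of tilting modules in $\sI(X)$. So $\sw(\id)$ is the sum of a coboundary and a map that factors through such a module. By Lemma~\ref{lem:surj}, the coboundary is $\sw(d\sigma + \sigma d)$ for some degree $-1$ endomorphism $\sigma$ of $T^\bullet$. By minimality, $\id - d\sigma - \sigma d$ is invertible on each $T^i$. Now apply~\eqref{eqn:unit}.
\end{proof}

\begin{cor}\label{cor:level1}
If $T^\bullet$ is the minimal tilting complex of $M$, then $V_1(M) = \bigcup_i V_1(T^i)$.
\end{cor}
\begin{proof}
Let $C$ be a maximal orbit in the union. If $C \not\subset V_1(M)$, then Lemma~\ref{lem:minimal} with $X = 0$ gives $\sW(\End T^i) = 0$ for all $i$, a contradiction.
\end{proof}

\begin{lem}\label{lem:generate}
Let $T \in \cT$.
\begin{enumerate}
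\item If $T$ is indecomposable and $\sW(\End T) \ne 0$, there is an indecomposable tilting $Z$-module $X$ with $\sI(X) = \sI(\sW(\End T))$ and $\sI(\sT(C,X)) = \sI(T)$.
\item If $X \in \sI(\sW(T))$ is an indecomposable tilting module, then $\sT(C,X) \in \sI(T)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Decompose $\End T$ into indecomposable summands. Since $\End_G(T)$ is local, the component $f$ of the identity in one of them is invertible. Then $\sw(f) \ne 0$, so this summand has the form $\sT(C,X)$. The automorphism $f$ factors through $\sT(C,X) \otimes T$, and $\sw(f)$ factors through $X$. Now use~\eqref{eqn:unit}.

(2) We first show that every tilting $Z$-module $X'$ is a summand of a tilting $G$-module. Extend the bundle with fiber $X'$ to an equivariant coherent sheaf on $\ol{C}$. As a graded $\bk[\fg]$-module, it is built from finitely many modules $N \otimes \bk[\fg]\la n\ra$ with $N$ a $G$-module. The weight-$0$ part of its derived fiber at $e$ is $X'$. So $X'$ lies in the thick subcategory generated by restrictions of tilting $G$-modules. These restrictions are tilting, and the claim follows from the uniqueness of minimal complexes.

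Thus $X$ is a summand of $\sW(T) \otimes N$ for some tilting $G$-module $N$. The minimal complex $T^\bullet$ of $T \otimes N^{(1)}$ has terms in $\sI(T)$. Since $\sH(T \otimes N^{(1)}) = \sH(T) \otimes N$, Lemma~\ref{lem:spectral} gives $H^i(\sW(T^\bullet)) \cong \sW(T) \otimes N(i)$, where $N(i)$ is a weight space of $\phi$. These modules are tilting, so the complex $\sW(T^\bullet)$ splits. Hence $X$ is a summand of some $\sW(T^i)$, and $\sT(C,X)$ is a summand of $T^i$.
\end{proof}

\subsection{Induction from the parabolic subgroup}

\begin{prop}\label{prop:induce}
For each tilting $L$-module $N$, there is a tilting $G$-module $T_N$ with the following properties:
\begin{enumerate}
\item $V_1(T_N) \subset \ol{C}$, and $\sW(\End T_N) \in \sI(N|_Z)$;
\item $(e,x') \in V(T_N)$ whenever $\bar x' \in V(N)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $A$ be the normal subgroup of $P$ with Lie algebra $\fa = \fg({\ge}2)$, and let $\Lambda = \St^{A_1}$ be the $P$-module of invariants under its Frobenius kernel. Put
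\[
K = R\Ind_P^G \End(\Lambda \otimes N^{(1)}),
\]
and let $T_N$ be the sum of the terms of the minimal tilting complex of $K$.

The module $\Lambda$ is injective over $P_1/A_1$, so its $P_1$-support lies in $\fa$. For tilting $T'$, the cohomology $H^\bullet(P_1, \End \Lambda \otimes T')^{(-1)}$ therefore defines a coherent sheaf $\cF$ on $G \times^P \fp$ that is supported on $G \times^P \fa$. Let $\cE$ be the vector bundle defined by $\End N$, and let $\rho: G \times^P \fp \to \fg$ be the natural map. By~\cite[I.6.12]{jantzen}, there is a spectral sequence of $\bk[\fg]$-modules from $R^\bullet\rho_*(\cF \otimes \cE)$ to $\sH(K \otimes T')$. In particular, $V_1(K) \subset \ol{C}$.

Near $C$, the map $\rho$ is finite on the support of $\cF$, so $\sH(K \otimes T') = \rho_*(\cF \otimes \cE)$ there. Filtering $\cF$ by powers of the ideal of $G \times^P \fa$, we see that this sheaf is an iterated extension of bundles on $C$ whose fibers have $\End N$ as a tensor factor. Hence $\sF(K \otimes T') \in \sI(N|_Z)$. Corollary~\ref{cor:level1} and Lemma~\ref{lem:minimal} give~(1).

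Since $\St$ is injective over $A_1$, the subquotients of its socle series over $A_1$ are tensor products of $\Lambda$ with $P$-modules. So $\St \in \sI(\Lambda)$ over $P$. By Lemma~\ref{lem:steinberg}, $(0,x') \in V(\Lambda)$. The homomorphisms attached to $(e,x')$ and $(0,x')$ differ by a factor with values in $A_1$, so $(e,x') \in V(\Lambda)$ as well. If $\bar x' \in V(N)$, then $(e,x') \in V(\Lambda \otimes N^{(1)})$. Lemma~\ref{lem:fixed}, applied at the base point of $G/P$, gives $(e,x') \in V(K) \subset V(T_N)$.
\end{proof}

\section{Determination of the support varieties}\label{sec:main}

We keep the notation of Section~\ref{sec:orbit}.

\begin{prop}\label{prop:upper}
Let $T \in \cT$ and $z \in \cN_{r-1}(Z^\circ)$. If $(e,z) \in V(T)$, then $z \in V(\sW(\End T))$.
\end{prop}
\begin{proof}
For $z = 0$, the claim is that $\sW(\End T) \ne 0$, which holds because $e \in V_1(T)$. Otherwise we may assume that the last entry of $z$ is nonzero. Let $E$, $Q$ and $\Gamma = \Gamma_z$ be as in \S\ref{ss:support}, and put $M_0 = \End(T \otimes Q^{(1)})$. The cocharacter $\phi$ rescales $e$ and fixes $z$. So the support of $H^\bullet(\Gamma,M_0)$ contains
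\[
\Pi = \{ (ae, \tau \cdot z) \mid a, \tau \in \bk \}.
\]
Suppose that $z \notin V(\sW(\End T))$. By~\eqref{eqn:test}, $\sW(\End T) \otimes \End Q$ is projective over $E$. We will contradict the lower bound on the growth of cohomology that comes from $\Pi$.

If $e = 0$, then $\sH(M_0) = \sW(\End T) \otimes \End Q$. The Lyndon--Hochschild--Serre spectral sequence shows that $H^\bullet(\Gamma,M_0)$ is finite-dimensional, although $\dim \Pi = 1$.

Let $e \ne 0$, and put $d = \dim C$. Choose a basis $\ell_0, \dots, \ell_n$ of $\fg^*$ such that $\ell_1, \dots, \ell_n$ vanish at $e$ and $\ell_1, \dots, \ell_{d-1}$ are independent on the tangent space $T_eC$. By~\cite{sfb}, every sufficiently high $p$-power $f_i$ of $\ell_i$ is the restriction to $G_1$ of a class $\tilde f_i \in H^\bullet(G_r,\bk)$ whose zero set in $\cN_r$ is $\{ \ell_i(x_1) = 0 \}$. For $1 \le i \le n$, put $M_i = M_{i-1} \otimes \cone(\tilde f_i)$. By Nakayama's lemma, the support of $H^\bullet(\Gamma,M_n)$ still contains $\Pi$. Since $\dim \Pi = 2$, the dimensions of the groups $H^k(\Gamma,M_n)$ are unbounded.

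We claim that the $f_i$ can be chosen so that the completed stalk of each $\sH(M_i)$ at $e$ is projective over $E$. For $i = 0$ this is Lemma~\ref{lem:stalk}. For $1 \le i < d$, the element $f_i$ is injective on the previous stalk, and the new stalk is its cokernel. For $i \ge d$, the previous stalk is supported on the line $\bk e$, and we choose $f_i$ to act on it by zero. The new stalk is then an extension of two copies of the previous one. This proves the claim.

The graded module $\sH(M_n)$ is supported on $\bk e$, so it is finitely generated over $\bk[f_0]$. Its homogeneous pieces have bounded dimension, and in high degrees it agrees with $\sH(M_n)[f_0^{-1}]$. The graded $\bk[f_0^{\pm 1}]$-module $H^1(E,\sH(M_n)[f_0^{-1}])$ vanishes at $e$, so it is zero. Thus all but finitely many homogeneous pieces of $\sH(M_n)$ are projective over $E$. Each remaining piece has $\End Q$ as a tensor factor, so its $E$-cohomology groups have bounded dimension. The spectral sequence now bounds the dimensions of the $H^k(\Gamma,M_n)$, a contradiction.
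\end{proof}

We come to the main result.

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group with $p > h$, and let $r \ge 1$.
\begin{enumerate}
\item For every tilting module $T$, the variety $V_r(T)$ is saturated.
\item Every closed saturated subset $Y \subset \cN_r$ is the support variety of a tilting module. In fact there is a tilting module $T$ with $V(T) = \widehat Y$.
\item If $T$ is an indecomposable tilting module, then $V_r(T) = Y_c$ for a unique type $c = c_r(T)$.
\item If $d \le c$ and $d \ne c$, then $d \prec c$. In particular, $\le$ is a partial order.
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $\dim G$ and, for fixed $G$, on $r$; the statements are trivial for $r = 0$. If $e \ne 0$, then $L$ and $Z^\circ$ have smaller dimension than $G$, so the theorem holds for them in all lengths. If $e = 0$, it holds for $L = Z = G$ in length $r-1$.

\emph{Step 1. For $T \in \cT$ and any $(e,x') \in \cN_\infty$, we have}
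\begin{equation}\label{eqn:fiber}
(e,x') \in V(T) \quad\Longleftrightarrow\quad \bar x' \in V(\sW(\End T)).
\end{equation}
For $e = 0$, the forward implication is Proposition~\ref{prop:upper}. For $e \ne 0$, it follows from that proposition, Lemma~\ref{lem:degen}, and part~(1) for $Z^\circ$.

Conversely, put $W = \sW(\End T)$ and suppose that $\bar x' \in V(W)$. We will find tilting $L$-modules $N$ and $N'$ such that
\begin{equation}\label{eqn:choose}
\bar x' \in V(N) \smallsetminus V(N'), \qquad N|_Z \in \sI(W \oplus N'|_Z).
\end{equation}
If $e = 0$, take $N = W$ and $N' = 0$. If $e \ne 0$, use~\eqref{eqn:finite} to choose $s$ such that $\bar x' \in \cN_s(Z^\circ)$ and $V(W) = \widehat{V_s(W)}$. Let $c'$ be the type of $\bar x'$ in $\cN_s(L)$. By part~(4) for $L$, the set $Y_{c'} \smallsetminus S_{c'}$ is closed and saturated. By part~(2) for $L$, we can take $V(N)$ and $V(N')$ to be the cylinders over $Y_{c'}$ and $Y_{c'} \smallsetminus S_{c'}$. By Lemma~\ref{lem:fusion} and part~(1) for $Z^\circ$, the set $S_{c'} \cap \cN_s(Z^\circ)$ lies in $V_s(W)$. So $V(N|_Z) \subset V(W \oplus N'|_Z)$, and~\eqref{eqn:choose} follows from Theorem~\ref{thm:thick}.

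By Proposition~\ref{prop:induce}, some indecomposable summand $T''$ of $T_N$ has $(e,x')$ in its support. By the forward implication, $\bar x' \in V(\sW(\End T''))$. Let $X$ be attached to $T''$ by Lemma~\ref{lem:generate}(1). Then $X \in \sI(W \oplus N'|_Z)$ and $\bar x' \in V(X)$. So $X \notin \sI(N'|_Z)$, and hence $X \in \sI(W)$. Lemma~\ref{lem:generate}(2), applied to $\End T$, gives $\sT(C,X) \in \sI(T)$. Thus $T'' \in \sI(T)$, and $(e,x') \in V(T)$.

\emph{Step 2. Proof of (1).} Let $T$ be any tilting module, and let $T_\bk$ be given by Proposition~\ref{prop:induce} for the trivial $L$-module. Then $T \otimes T_\bk$ lies in $\cT$, and its support agrees with $V(T)$ on the tuples with first entry in $C$. Apply~\eqref{eqn:fiber} to this module. By part~(1) for $Z^\circ$ in length $r-1$ and Lemma~\ref{lem:fusion}, whether $(e,x')$ lies in $V_r(T)$ depends only on the type of $\bar x'$ in $L$.

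\emph{Step 3. Proof of (4).} Let $c = (C,c')$. Choose a tilting $L$-module $N$ with $V(N) = \widehat{Y_{c'}}$. Proposition~\ref{prop:induce}, together with~\eqref{eqn:cylinder}, \eqref{eqn:fiber} and part~(4) for $L$, gives
\begin{equation}\label{eqn:sandwich}
\widehat{S_c} \subset V(T_N) \subset \widehat{S_c} \cup \bigcup_{d \prec c} \widehat{S_d}.
\end{equation}
The set $V_r(T_N)$ is closed and saturated, so it contains $Y_c$. This proves~(4).

\emph{Step 4. Proof of (2).} It is enough to find, for each $c$, a tilting module $T_c$ with $V(T_c) = \widehat{Y_c}$. By induction on $\prec$, assume that $T_d$ has been found for all $d \prec c$. Put
\[
T^- = \bigoplus_{d \prec c} T_d, \qquad T^\partial = \bigoplus_{d < c} T_d.
\]
By Proposition~\ref{prop:realize}, there is a $K \in \sD(G)$ with $V(K) = \widehat{Y_c}$. By~(4), $V(T^-)$ is the union of the $\widehat{S_d}$ with $d \prec c$, and $V(K) \cap V(T^-) = V(T^\partial)$. So Theorem~\ref{thm:thick} and~\eqref{eqn:sandwich} give
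\[
K \otimes T^- \in \sI(T^\partial), \qquad T_N \in \sI(K \oplus T^-).
\]

The first statement implies that, in the quotient $\sD(G)/\sI(T^\partial)$, there are no nonzero morphisms in either direction between $\sI(K)$ and $\sI(T^-)$. Let $T$ be an indecomposable summand of $T_N$. In the idempotent completion of the quotient, it is then a direct sum of two objects, lying in the thick subcategories generated by these two ideals. By Lemma~\ref{lem:full}, the endomorphism ring of $T$ in the quotient is a quotient of the local ring $\End_G(T)$. So one of the two objects is zero. Consequently, $V(T)$ is contained in $\widehat{Y_c}$ or in $V(T^-)$.

Let $T_c$ be the sum of $T^\partial$ and of the summands of the first kind. Since $V(T^-)$ does not meet $\widehat{S_c}$, it follows from~\eqref{eqn:sandwich} that $V(T_c) = \widehat{Y_c}$.

\emph{Step 5. Proof of (3).} By~(1), $V_r(T)$ is a finite union of sets $Y_{c_i}$. By~\eqref{eqn:cylinder} and Theorem~\ref{thm:thick}, $T \in \sI(\bigoplus_i T_{c_i})$. As $T$ is indecomposable, it lies in one of the ideals $\sI(T_{c_i})$, and then $V_r(T) = Y_{c_i}$. Uniqueness follows from~(4).
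\end{proof}

By Lemma~\ref{lem:generate}(1), every indecomposable tilting module generates the same ideal as some $\sT(C,X)$. For these modules the type is found recursively.

\begin{prop}\label{prop:lv}
Let $X$ be an indecomposable tilting $Z$-module, and let $X_0$ be an indecomposable summand of $X|_{Z^\circ}$. Then $c_r(\sT(C,X)) = (C,c')$, where $c'$ is the type $c_{r-1}(X_0)$, regarded as a type for $L$.
\end{prop}
\begin{proof}
Put $T = \sT(C,X)$ and $c = (C,c')$. The summands of $X|_{Z^\circ}$ are conjugate under $Z$, so $V_{r-1}(X)$ is the smallest closed, saturated, $Z$-stable set containing the stratum of type $c_{r-1}(X_0)$. By~\eqref{eqn:fiber}, $V(\sW(\End T_c))$ is the cylinder over a set with these properties. So it contains $V(X)$, by~\eqref{eqn:cylinder}. Theorem~\ref{thm:thick} and Lemma~\ref{lem:generate}(2) give $T \in \sI(T_c)$. Hence $T \in \cT$ and $V_r(T) \subset Y_c$.

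On the other hand, $X = \sW(T)$ is a module over $\sW(\End T)$, so $V(X) \subset V(\sW(\End T))$. By~\eqref{eqn:fiber}, $V_r(T)$ contains $S_c$.
\end{proof}

For $r = 1$ this says that $V_1(\sT(C,X)) = \ol{C}$, as predicted by Humphreys.

\section{Applications and consequences}\label{sec:appl}

\subsection{The order on tensor ideals}

\begin{cor}\label{cor:order}
The assignment $T \mapsto V(T)$ induces an isomorphism from the lattice of finitely generated thick tensor ideals of $\Tilt(G)$ to the lattice of cylinders $\widehat Y$, where $Y$ is a closed saturated subset of some $\cN_r$. For indecomposable tilting modules $T$ and $T'$, the following are equivalent:
\begin{enumerate}
\item $T'$ is a summand of $T \otimes T''$ for some tilting module $T''$;
\item $c_r(T') \le c_r(T)$ for all $r$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem~\ref{thm:thick}, $T' \in \sI(T)$ if and only if $V(T') \subset V(T)$. Now use~\eqref{eqn:finite} and Theorem~\ref{thm:main}.
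\end{proof}

Every thick tensor ideal is the union of its finitely generated subideals, so this describes all of them. By~\cite[\S7]{ahr:hum}, condition~(1) for modules in the principal block is the preorder that defines the antispherical $p$-cells. Thus the order on these cells is generated by degenerations of strata.

\subsection{Minimal tilting complexes}

\begin{cor}\label{cor:minimal}
Let $T^\bullet$ be the minimal tilting complex of $M \in \sD(G)$. Then $\bigcup_i V_r(T^i)$ is the smallest closed saturated set containing $V_r(M)$. In particular, if $\lambda$ is dominant, then the support of the indecomposable tilting module of highest weight $\lambda$ is the smallest closed saturated subset of $\cN_r$ that contains the support of some module having $\lambda$ as a maximal weight.
\end{cor}
\begin{proof}
The union is closed and saturated, and it contains $V_r(M)$. Let $Y$ be any set with these properties, and choose a tilting module $T$ with $V(T) = \widehat Y$. By~\eqref{eqn:cylinder} and Theorem~\ref{thm:thick}, $M \in \sI(T)$, so all the $T^i$ lie in $\sI(T)$. For the last claim, note that if $\lambda$ is a maximal weight of a module, then comparing characters shows that the tilting module of highest weight $\lambda$ occurs in its minimal complex.
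\end{proof}

\subsection{Finite subgroups}

Let $g_1, \dots, g_n$ be a basis of an elementary abelian $p$-subgroup of $G(\bk)$, and put $y_i = \log g_i$. For $a \in \bk^n \smallsetminus 0$, let $x(a)_j = \sum_i a_i^{p^{1-j}}y_i$. By~\eqref{eqn:linear}, the element $\sum_i a_i(g_i - 1)$ acts freely on a module $M$ if and only if $(x(a)_1, \dots, x(a)_s) \notin V_s(M)$ for large $s$. So Theorem~\ref{thm:main} also describes the rank varieties of tilting modules over all such subgroups: for an indecomposable $T$, the point $a$ lies in the rank variety exactly when the type of this tuple is at most $c_s(T)$.

\subsection{Examples}

For $G = PGL_3$, the group $Z^\circ$ is a torus unless $e = 0$. A type therefore records only the position and the orbit of the first nonzero entry. The minimal orbit meets the center of $\fu$, so the $2r+1$ types of length $r$ are totally ordered. The support varieties of nonzero tilting modules are the sets
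\[
\{ x_1 = \cdots = x_k = 0 \} \qquad\text{and}\qquad \{ x_1 = \cdots = x_k = 0,\ x_{k+1}^2 = 0 \}.
\]
This recovers the known chain of tensor ideals.

Next let $G = GL_n$ with $n \ge 4$, and let $r = 2$. Let $c = (C,0)$, where $C$ is the minimal orbit. The stratum $S_c$ consists of the conjugates of the pairs $(e,y)$ with $y \in \fg({\ge}1)$. Its closure is saturated:
\[
Y_c = S_c \cup \big( \{0\} \times \ol{C_{[3,1^{n-3}]}} \big).
\]
This set does not contain $V_2(\St) = \{0\} \times \cN$. So there are tilting modules that are not projective over $G_1$ but whose tensor ideal does not contain the Steinberg module. In particular, the order $\le$ differs from the lexicographic order.

Finally, let $G = GL_4$ and $c = (C_{[2,2]},0)$. Here $\ol{S_c}$ consists of the conjugates of pairs in the nilradical of the parabolic subalgebra with blocks of sizes $2,2$. It contains the pair of matrix units $(E_{14},E_{23})$. This pair has the same type as $(E_{14}, E_{12}+E_{23}+E_{34})$, which is not in $\ol{S_c}$, since its second entry does not square to zero. Thus $Y_c \ne \ol{S_c}$, and ``smallest closed saturated set'' cannot be replaced by ``closure'' in Theorem~\ref{thm:main}.

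\end{document}
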